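\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{Area-minimizing two-spheres beyond dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

By the Gauss-Bonnet theorem, a two-sphere with scalar curvature $R \geq 2$ has area at most $4\pi$. One would like to know in which manifolds of higher dimension a lower bound for $R$ still produces an essential two-sphere of small area. For a closed connected Riemannian manifold $(M,g)$, put
\[\mathscr{A}(M,g) = \inf \{\area(S^2,f^*g) : \text{$f: S^2 \to M$ is not null-homotopic}\},\]
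where $f$ is smooth, and $\mathscr{A}(M,g) = \infty$ if $\pi_2(M) = 0$.

Bray, Brendle, and Neves \cite{BBN} proved that $\mathscr{A}(M,g) \inf_M R \leq 8\pi$ on every three-manifold with $\pi_2(M) \neq 0$, with equality only for quotients of a round cylinder. Xu \cite{Xu} lowered the constant for three-manifolds which are not covered by $S^2 \times \mathbb{R}$ (see also \cite{He-Li}). Zhu \cite{Zhu} extended the inequality and the rigidity statement to manifolds of dimension $n \leq 7$ which map to $S^2 \times T^{n-2}$ with non-zero degree, and Gromov and Zhu \cite{Gromov-Zhu} replaced the torus by an iso-enlargeable manifold.

It has been an open question whether $\mathscr{A}(M,g) \inf_M R$ is bounded from above on $S^2 \times S^2$ and on $\CP^n$; see \cite{Richard}, \cite{Richard-Zhu}, and the account in \cite{Stryker}. Richard \cite{Richard} obtained a bound for sufficiently stretched metrics on $S^2 \times S^2$. Bounds are also known for the homological two-systole of K\"ahler metrics \cite{Sha}, \cite{Tsiamis}, and for the stable two-systole of arbitrary metrics \cite{Stryker}, \cite{CHZ}.

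Our first result gives the sharp inequality in dimension four under a hypothesis on the fundamental group alone. Recall that a group is virtually free if it has a free (possibly trivial) subgroup of finite index. Let $\lambda(g)$ be the lowest eigenvalue of $-4\Delta + R$, so that $\lambda(g) \geq \inf_M R$.

\begin{theorem}
\label{sharp}
Let $(M,g)$ be a closed four-manifold with $\lambda(g) > 0$ whose fundamental group is not virtually free. Then $\pi_2(M) \neq 0$, and
\begin{equation}
\label{inequality}
\mathscr{A}(M,g) \, \lambda(g) \leq 8\pi.
\end{equation}
In particular, $\mathscr{A}(M,g) \inf_M R \leq 8\pi$. Equality holds in either estimate if and only if the universal cover of $(M,g)$ is the product of a round two-sphere and a flat plane.
\end{theorem}

Theorem \ref{sharp} contains the theorem of \cite{BBN}. Indeed, a closed three-manifold $N$ with $\pi_2(N) \neq 0$ has infinite fundamental group, so $\pi_1(N \times S^1)$ has one end and is not virtually free. Theorem \ref{sharp} also contains the bounds for $\mathscr{A}$ quoted above from \cite{Zhu} and \cite{Gromov-Zhu} when $n=4$, because their hypotheses force $H^2(\pi_1(M);\mathbb{Q}) \neq 0$. Note that every finitely presented group is the fundamental group of a closed four-manifold with $R > 0$ \cite{Carr}.

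Our second result shows that, without the hypothesis on $\pi_1(M)$, no constant can take the place of $8\pi$, even on a fixed manifold. In particular, the question about $S^2 \times S^2$ and $\CP^n$ has a negative answer. Let $\sys_2(M,g)$ be the infimum of the areas of piecewise smooth maps from closed oriented surfaces to $M$ which are non-zero in $H_2(M;\mathbb{R})$. For the manifolds in the next theorem, $H_2(M;\mathbb{Z})$ has no torsion, so this is the usual homological two-systole.

\begin{theorem}
\label{unbounded}
Let $M$ be one of the following manifolds:
\begin{itemize}
\item $\CP^n$, where $n \geq 2$;
\item $S^2 \times S^2$, or more generally any connected sum of copies of $\CP^2$, $\overline{\CP}{}^2$, $S^2 \times S^2$, and $S^1 \times S^3$ with $b_2(M) > 0$.
\end{itemize}
Then, for every $A > 0$, there is a smooth metric $g$ on $M$ such that
\[R \geq 1, \qquad \mathscr{A}(M,g) \geq A, \qquad \sys_2(M,g) \geq A.\]
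\end{theorem}

By the theorems of Lichnerowicz, Donaldson, and Freedman, this list includes, up to homeomorphism, every closed simply connected four-manifold with $\pi_2 \neq 0$ and $R > 0$. Taking products with large spheres and flat tori, we see that $\mathscr{A} \inf R$ is also unbounded on $(S^2)^k \times T^l$ for $k \geq 2$ and $l \geq 0$. By Stallings' theorem, a finitely generated group which is torsion-free and virtually free is free. We therefore have the following dichotomy.

\begin{corollary}
Let $G$ be a finitely presented torsion-free group. The supremum of $\mathscr{A}(M,g) \inf_M R$ over all closed Riemannian four-manifolds with $\pi_1(M) \cong G$ and $\pi_2(M) \neq 0$ is infinite if $G$ is free, and is at most $8\pi$ otherwise.
\end{corollary}

We do not settle the case of a general virtually free group with torsion.

Let us indicate the ideas involved and their origin. The proof of (\ref{inequality}) uses Gromov's $\mu$-bubbles \cite{Gromov}, \cite{Chodosh-Li}, together with a variant of the linking argument by which Chodosh, Li, and Liokumovich \cite{CLL} showed that $\pi_1(M)$ is virtually free when $R > 0$ and $\pi_2(M) = 0$. The point is that only spheres of area at most $8\pi/\lambda(g) + o(1)$ have to be filled. In the case of equality we enlarge the metric and differentiate the eigenvalue, a device taken from \cite{Gromov-Zhu}.

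For Theorem \ref{unbounded}, we use the fact that $\CP^2$ can be obtained from a weighted projective plane with arbitrarily large weights by replacing the singular points with rational homology balls \cite{Hacking-Prokhorov}. The weighted projective plane has sectional curvature at least $1$, and yet every essential surface in its regular part has large area. We attach the rational homology balls along very long necks. A surface of moderate area can then be cut off in the necks, and is therefore null-homologous. A doubling construction gives $S^2 \times S^2$, and surgery gives $\CP^n$. There is no conflict with the bounds for the stable systole, since a large multiple of any class can avoid the necks. The analogous failure of a bound in terms of the volume was found by Katz and Suciu \cite{Katz-Suciu}.

\section{Proof of (\ref{inequality})}

For a smooth function $\varphi$ on a Riemannian manifold $N$, we write
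\[S_N(\varphi) = R_N - 2 \, \Delta_N \varphi - |\nabla \varphi|^2.\]
The first two lemmas are versions of known estimates (cf. \cite{Gromov}, \cite{Chodosh-Li}). We include the computations because we need this particular weight.

\begin{lemma}
\label{bubble}
Let $N$ be an oriented Riemannian manifold without boundary of dimension $2$, $3$, or $4$, and suppose that $S_N(\varphi) \geq \mu$. Let $\rho: N \to [0,\infty)$ be a proper $1$-Lipschitz function, and let $s \geq 0$, $\varepsilon > 0$, and $L > 2\pi/\sqrt{\varepsilon}$. Then there is a compact domain $\Omega$ with smooth, possibly empty, boundary $\Sigma$ such that
\[\{\rho \leq s\} \subset \Omega \setminus \Sigma, \qquad \Omega \subset \{\rho < s+L\},\]
and there is a smooth function $\psi$ on $\Sigma$ with $S_\Sigma(\psi) \geq \mu - \varepsilon$.
\end{lemma}

\textbf{Proof.}
Approximating $\rho$, we find a smooth function $\tilde\rho$ and regular values $a < b$ with the following properties: $b - a > 2\pi/\sqrt{\varepsilon}$; $\{\rho \leq s\} \subset \{\tilde\rho < a\}$; $\{\tilde\rho \leq b\} \subset \{\rho < s+L\}$; and $|\nabla \tilde\rho| \leq 1$ on the band $\{a < \tilde\rho < b\}$. On this band, let
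\[h = \kappa \cot \frac{\kappa \, (\tilde\rho - a)}{2}, \qquad \kappa = \frac{2\pi}{b-a}.\]
Then $h^2 - 2|\nabla h| \geq -\kappa^2 \geq -\varepsilon$. Fix a regular sublevel set $\Omega_0$ of $\tilde\rho$ at a level between $a$ and $b$, and minimize
\[\int_{\partial \Omega} e^\varphi - \int_N (\chi_\Omega - \chi_{\Omega_0}) \, h \, e^\varphi\]
among sets which agree with $\Omega_0$ outside a compact subset of the band. Since $h \to \infty$ as $\tilde\rho \to a$ and $h \to -\infty$ as $\tilde\rho \to b$, there is a minimizer $\Omega$ with smooth boundary $\Sigma$ (see \cite{Chodosh-Li}, Section 3).

Let $\nu$ be the outward unit normal. The first variation gives $H + \partial_\nu \varphi = h$. By the second variation, the first eigenfunction $v > 0$ of the stability operator on each component of $\Sigma$ satisfies
\[-\Delta_\Sigma v - \langle \nabla^\Sigma \varphi,\nabla^\Sigma v \rangle \geq Q \, v,\]
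where $Q = |I\!I|^2 + \Ric(\nu,\nu) - D^2\varphi(\nu,\nu) + \partial_\nu h$. Put $\psi = \varphi + \log v$. Using the identities
\begin{align*}
R_\Sigma &= R_N - 2 \Ric(\nu,\nu) + H^2 - |I\!I|^2, \\
\Delta_N \varphi &= \Delta_\Sigma \varphi + D^2\varphi(\nu,\nu) + H \, \partial_\nu \varphi,
\end{align*}
we compute
\begin{align*}
S_\Sigma(\psi) &\geq R_\Sigma - 2 \, \Delta_\Sigma \varphi - |\nabla^\Sigma \varphi|^2 + 2Q + |\nabla^\Sigma \log v|^2 \\
&\geq S_N(\varphi) + |I\!I|^2 + (H + \partial_\nu \varphi)^2 + 2 \, \partial_\nu h \\
&\geq \mu + h^2 - 2 |\nabla h|.
\end{align*}
The right hand side is at least $\mu - \varepsilon$. \\

\begin{lemma}
\label{sphere}
Let $\Sigma$ be a closed connected oriented surface with $S_\Sigma(\psi) \geq \mu > 0$. Then $\Sigma$ is a sphere of area at most $8\pi/\mu$ and diameter at most $2\pi/\sqrt{\mu}$.
\end{lemma}

\textbf{Proof.}
Integration gives $\mu \area(\Sigma) \leq 4\pi \chi(\Sigma)$, which proves the first two claims. Suppose that $d(p,q) > 2\pi/\sqrt{\mu}$. We apply Lemma \ref{bubble} with $\rho = d(p,\cdot)$, $s = 0$, $L = d(p,q)$, and $\varepsilon$ slightly smaller than $\mu$. The resulting domain contains $p$ but not $q$, so its boundary contains a closed curve. On this curve there is a function $\eta$ with $-2\eta'' - (\eta')^2 > 0$, which is impossible at a minimum of $\eta$. \\

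Now let $(M,g)$ be as in Theorem \ref{sharp}, and let $\tilde M$ be its universal cover.

\begin{lemma}
\label{filling}
For each $D > 0$ there is a number $D'$ such that every null-homologous two-cycle in $\tilde M$ of diameter at most $D$ bounds a chain in its closed $D'$-neighborhood.
\end{lemma}

\textbf{Proof.}
Choose a compact smooth domain $K \subset \tilde M$ such that every set of diameter at most $D$ can be moved into $K$ by a deck transformation. The kernel of $H_2(K;\mathbb{Z}) \to H_2(\tilde M;\mathbb{Z})$ is finitely generated. Hence it maps to zero in $H_2(K';\mathbb{Z})$ for some compact set $K' \supset K$. We take $D'$ to be the diameter of $K'$. \\

Write $\lambda = \lambda(g)$, and let $e^{\varphi/2}$ be the positive first eigenfunction of $-4\Delta + R$, normalized by $\int_M e^\varphi = 1$. Then $S_M(\varphi) = \lambda$. Suppose that $\mathscr{A}(M,g) > 8\pi/\lambda$; this includes the case $\pi_2(M) = 0$. Fix $\varepsilon > 0$ such that $\mu = \lambda - 2\varepsilon$ is positive and $8\pi/\mu < \mathscr{A}(M,g)$. Fix $L > 2\pi/\sqrt{\varepsilon}$, let $D'$ be given by Lemma \ref{filling} for $D = 2\pi/\sqrt{\mu}$, and choose $r > 4D' + 2L$.

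A finitely generated group which is quasi-isometric to a tree is virtually free (see \cite{Drutu-Kapovich}, Chapter 20). Thus $\tilde M$ is not quasi-isometric to a tree. By Manning's bottleneck criterion (\cite{Manning}, Theorem 4.6), it follows that there are points $x,y \in \tilde M$, a minimizing geodesic $\sigma$ from $x$ to $y$ with midpoint $m$, and a path $\tau$ from $y$ to $x$ which stays at distance at least $r$ from $m$. Let $\gamma$ be the loop formed by $\sigma$ and $\tau$, and put $s = d(x,m)$. Note that $s \geq r$.

We apply Lemma \ref{bubble} to $\tilde M$, with the function $d(x,\cdot)$ and the level $s$. This gives a compact domain which contains $x$ but not $y$. Its boundary $N$ lies in the region $\{s < d(x,\cdot) < s+L\}$. Therefore $\sigma$ has intersection number $\pm 1$ with $N$, and $\sigma \cap N$ lies within distance $L$ of $m$.

Next we apply Lemma \ref{bubble} to $N$, with the weight just obtained, the function $d(m,\cdot)|_N$, and the level $r/2$. We obtain a compact domain $\Omega \subset N$ and a function $\psi$ with $S_{\partial\Omega}(\psi) \geq \mu$. Since $L < r/2$, the domain $\Omega$ contains $\sigma \cap N$ in its interior and is disjoint from $\tau$. Hence
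\begin{equation}
\label{intersection}
\gamma \cdot \Omega = \pm 1.
\end{equation}

Consider a point $p \in \partial\Omega$. We have $d(p,\tau) \geq r/2 - L > D'$. If $q \in \sigma$, then $d(q,m) = |d(x,q) - s| \leq d(p,q) + L$. Consequently,
\[\frac{r}{2} \leq d(p,m) \leq 2 \, d(p,q) + L,\]
and so $d(p,q) > D'$. Thus the distance from $\partial\Omega$ to $\gamma$ exceeds $D'$.

By Lemma \ref{sphere}, each component of $\partial\Omega$ is a sphere of diameter at most $D$ and area less than $\mathscr{A}(M,g)$. Such a sphere is null-homotopic in $\tilde M$. By Lemma \ref{filling}, it bounds a chain which is disjoint from $\gamma$. Subtracting these chains from $\Omega$ and using (\ref{intersection}), we obtain a three-cycle whose intersection number with $\gamma$ is $\pm 1$. As $\tilde M$ is simply connected, this is a contradiction, and (\ref{inequality}) is proved.

\section{The case of equality}

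If $\tilde M$ is the product of a round two-sphere and a flat plane, then both estimates in Theorem \ref{sharp} are equalities. Conversely, equality in either of them implies $\mathscr{A}(M,g) \, \lambda(g) = 8\pi$. We assume this from now on, and define $\varphi$ as above.

\begin{proposition}
\label{bakry.emery}
We have $\Ric - D^2\varphi \geq 0$ on $M$.
\end{proposition}

\textbf{Proof.}
Let $k$ be a positive semidefinite symmetric two-tensor, and put $g_t = g + tk$. For $t \geq 0$ we have $\mathscr{A}(M,g_t) \geq \mathscr{A}(M,g)$. Applying (\ref{inequality}) to $g_t$, we get $\lambda(g_t) \leq \lambda(g)$. The first variation formula for $\lambda$ (\cite{Perelman}, Sections 1 and 2) now yields
\[0 \geq \frac{d}{dt} \lambda(g_t) \Big|_{t=0} = -\int_M \langle \Ric - D^2\varphi,k \rangle \, e^\varphi.\]
Since $k \geq 0$ is arbitrary, $\Ric - D^2\varphi$ is positive semidefinite. \\

We now use the splitting theorem of Lichnerowicz (see \cite{Wei-Wylie}, Section 6). It states that the universal cover of a closed manifold with $\Ric - D^2\varphi \geq 0$ is isometric to $\Sigma \times \mathbb{R}^j$, where $\Sigma$ is closed and simply connected, and that $\varphi$ lifts to a function on $\Sigma$. In our situation $j \geq 2$, since $\tilde M$ is not quasi-isometric to a tree. Moreover, $g$ is not flat, since $\lambda > 0$. Hence $j = 2$ and $\Sigma$ is a two-sphere. In particular, $\mathscr{A}(M,g) = \area(\Sigma)$. Integrating the equation $S_\Sigma(\varphi) = \lambda$ gives
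\[8\pi = \lambda \area(\Sigma) = 8\pi - \int_\Sigma |\nabla \varphi|^2.\]
Therefore $\varphi$ is constant and $R_\Sigma = \lambda$. So $\Sigma$ is round, and Theorem \ref{sharp} is proved.

\section{Proof of Theorem \ref{unbounded} in dimension four}
\label{dimension.four}

By a \textit{piece} we mean a compact connected Riemannian manifold whose metric is a product near the boundary. Note that $\sys_2(P) = \infty$ if $H_2(P;\mathbb{R}) = 0$.

\begin{lemma}
\label{necks}
Consider a finite or countable family of pieces, belonging to finitely many isometry classes, each of which satisfies $\sys_2 > A$. Suppose that their boundary components are matched in pairs by isometries, and let $M_\ell$ be the manifold obtained by joining each pair with a product cylinder of length $\ell$. Then $\sys_2(M_\ell) \geq A$ for all sufficiently large $\ell$.
\end{lemma}

\textbf{Proof.}
Otherwise there is a smooth map $f: \Sigma \to M_\ell$ of area less than $A$ which is non-zero in $H_2(M_\ell;\mathbb{R})$. Let $t$ be the length coordinate on the union of the cylinders. By the coarea formula, $t \circ f$ has a regular value $t_0 \in (0,\ell)$ such that the restriction of $f$ to the circles $\{t \circ f = t_0\}$ has total length at most $A/\ell$. If $\ell$ is large, each of these loops lies in a small geodesic ball of its cross-section, and bounds a disk there whose area is at most the square of its length.

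We cut $\Sigma$ along these circles and cap off both sides with the disks. The homology class is unchanged, and the area increases by at most $2A^2/\ell^2$. Some component of the new surface is non-zero in $H_2(M_\ell;\mathbb{R})$. This component lies in a single piece $P$, extended by parts of the adjacent cylinders. Retracting these onto $\partial P$ does not increase area. Hence $\sys_2(P) \leq A + 2A^2/\ell^2$, which is false for large $\ell$. \\

Let $w_0,w_1,w_2 > 1$ be pairwise coprime integers. The weighted projective plane $Z = \CP(w_0,w_1,w_2)$ is the quotient of the unit sphere $S^5 \subset \mathbb{C}^3$ by the circle action
\[(z_0,z_1,z_2) \mapsto (e^{iw_0t} z_0,e^{iw_1t} z_1,e^{iw_2t} z_2).\]
The action is free away from the three coordinate circles. Thus $Z$ is an orbifold with three singular points $p_0,p_1,p_2$, whose links are lens spaces.

\begin{proposition}
\label{weighted}
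Let $F \subset Z$ be a finite set containing $p_0,p_1,p_2$, and let $X$ be the complement of small open balls around the points of $F$. Then $X$ is simply connected. For every sufficiently small $\delta > 0$, there is a metric which makes $X$ a piece with boundary of constant curvature $\delta^{-2}$, and which satisfies
\[R \geq 1, \qquad \sys_2(X) \geq \pi \min \{w_0,w_1,w_2\}.\]
\end{proposition}

\textbf{Proof.}
Let $h$ be the quotient metric on $Z$. By O'Neill's formula, its sectional curvature is at least $1$, so $R_h \geq 12$.

The preimage of $Z \setminus F$ in $S^5$ is the complement of finitely many circles, and is therefore $2$-connected. It is a principal circle bundle over $Z \setminus F$. By the homotopy exact sequence, $Z \setminus F$ is simply connected, and the Euler class defines an isomorphism $H_2(Z \setminus F;\mathbb{Z}) \to \mathbb{Z}$. Write $z_j = x_j + iy_j$, and consider the form
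\[\alpha = \sum_{j=0}^2 \frac{1}{w_j} \, (x_j \, dy_j - y_j \, dx_j).\]
It is invariant, and its value on the generator of the action is $\sum_j |z_j|^2 = 1$. Hence $\alpha$ is a connection form, and $d\alpha = 2 \sum_j w_j^{-1} \, dx_j \wedge dy_j$ descends to the curvature form $\omega$ on $Z \setminus F$. Put $w = \min_j w_j$. Taking horizontal lifts, we see that $|\omega(e_1,e_2)| \leq 2/w$ whenever $e_1,e_2$ are $h$-orthonormal. Consequently, every homologically non-trivial map $f: \Sigma \to Z \setminus F$ satisfies
\begin{equation}
\label{calibration}
2\pi \leq \bigg| \int_\Sigma f^*\omega \bigg| \leq \frac{2}{w} \area(\Sigma,f^*h).
\end{equation}

It remains to make the ends cylindrical without decreasing the metric. We use a conformal version of the neck construction in \cite{Gromov-Lawson}. Let $r$ be the distance from $F$, and choose a smooth function $\psi \geq 0$ on $Z \setminus F$ which equals $1/r$ near $F$. There we have $\Delta \psi = -r^{-3} + O(r^{-1})$. Hence $\Delta \psi \leq -\frac{1}{2} \psi^3 + C$ on $Z \setminus F$ for some constant $C$. Put $u = 1 + \delta\psi$. If $\delta$ is small, the scalar curvature of $u^2 h$ is
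\[\frac{R_h \, u - 6 \, \Delta u}{u^3} \geq \frac{12 + 3\delta\psi^3 - 6C\delta}{(1+\delta\psi)^3} \geq \frac{8 \, (1 + \delta^3\psi^3)}{(1+\delta\psi)^3} \geq 2.\]
Near a point of $F$, write $h = dr^2 + r^2 \sigma_r$, where $\sigma_r$ converges to a metric $\sigma_0$ of curvature $1$ on the link. With $t = -\log r$, we have
\[u^2 h = (\delta + e^{-t})^2 \, (dt^2 + \sigma_{e^{-t}}).\]
As $T \to \infty$, this metric converges in $C^2$ on $\{T \leq t \leq T+1\}$ to the cylinder $\delta^2 (dt^2 + \sigma_0)$, while $h$ converges to zero. For large $T$, we may therefore interpolate to the cylinder on this region so that the new metric satisfies $R \geq 1$ and is still at least $h$. We then truncate each end at $t = T+2$. The bound for $\sys_2(X)$ follows from (\ref{calibration}). \\

A Markov triple is a solution of $a^2 + b^2 + c^2 = 3abc$ in positive integers; its entries are pairwise coprime. Any three consecutive terms of the sequence
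\[m_1 = m_2 = 1, \quad m_3 = 2, \quad m_{j+3} = 3 \, m_{j+1} m_{j+2} - m_j\]
form a Markov triple. The sequence tends to infinity, and $m_j$ is even when $j \equiv 3 \pmod 4$. Hence there are Markov triples $a < b < c$ with $c$ even and $a$ arbitrarily large.

For coprime integers $p > q > 0$, let $B_{p,q}$ be the Milnor fiber of the $\mathbb{Q}$-Gorenstein smoothing of the cyclic quotient singularity $\frac{1}{p^2}(1,pq-1)$. This is a compact four-manifold bounded by a lens space. We need three known facts.

\begin{proposition}
\label{facts}
\begin{itemize}
\item[(i)] $B_{p,q}$ has a handle decomposition with exactly one handle of each index $0$, $1$, and $2$, and its fundamental group is $\mathbb{Z}_p$. In particular, $H_2(B_{p,q};\mathbb{R}) = 0$ and $H^2(B_{p,q};\mathbb{Z}) = \mathbb{Z}_p$.
\item[(ii)] $B_{p,q}$ is diffeomorphic to the region enclosed by a large coordinate sphere in a Ricci-flat, asymptotically locally Euclidean manifold.
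\item[(iii)] Let $(a,b,c)$ be a Markov triple with $a,b,c > 1$, and let $X$ be the complement of small balls around the singular points of $\CP(a^2,b^2,c^2)$. Then there is a smooth decomposition
\begin{equation}
\label{decomposition}
\CP^2 = X \cup B_a \cup B_b \cup B_c,
\end{equation}
where each $B_p$ is of the form $B_{p,q}$ and is glued to the link of the singular point of order $p^2$.
\end{itemize}
\end{proposition}

For (i), see \cite{Lekili-Maydanskiy}. The manifold in (ii) is a free $\mathbb{Z}_p$-quotient of a Gibbons-Hawking space; see \cite{Suvaina}, Section 5. Statement (iii) expresses the fact that $\CP(a^2,b^2,c^2)$ has a $\mathbb{Q}$-Gorenstein smoothing with general fiber $\CP^2$; see \cite{Hacking-Prokhorov} and \cite{Evans-Smith}.

\begin{lemma}
\label{balls}
For every sufficiently small $\delta > 0$, there is a metric with $R \geq 1$ which makes $B_{p,q}$ a piece with boundary of constant curvature $\delta^{-2}$.
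\end{lemma}

\textbf{Proof.}
Let $k$ be the Ricci-flat metric in Proposition \ref{facts} (ii), and let $r$ be a smooth positive function which agrees with the Euclidean radius near infinity. Then $\Delta r^{-1} = -(1 + o(1)) \, r^{-3}$ at infinity. We can therefore choose a smooth function $\chi \geq 0$ with compact support such that $\chi > \Delta r^{-1}$ everywhere. The decaying solution of $\Delta v = -\chi$ is nonnegative and satisfies $D^j v = O(r^{-2-j})$ for $j \leq 2$. Put $u = r^{-1} + v$. The metric $u^2 k$ has scalar curvature $-6u^{-3} \Delta u > 0$. At infinity it converges in $C^2$ to a cylinder over a lens space of curvature $1$. We interpolate to this cylinder far out, truncate, and multiply the metric by $\delta^2$. \\

The next result provides a similar decomposition of $S^2 \times S^2$. The round handle in its proof also appears in \cite{EMPR}.

\begin{proposition}
\label{double}
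Suppose that $c$ is even in (\ref{decomposition}). Then the double of $W = X \cup B_a \cup B_b$ is diffeomorphic to $S^2 \times S^2$.
\end{proposition}

\textbf{Proof.}
By Proposition \ref{facts} (i), $W$ is obtained from $X$ by attaching handles of index at least $2$. Hence $W$ is simply connected. The exact sequence
\[H_2(W) \to H_2(\CP^2) \to H_2(B_c,\partial B_c) \cong \mathbb{Z}_c \to H_1(W) = 0\]
shows that every class in $H_2(W;\mathbb{Z})$ has degree divisible by $c$ in $\CP^2$. Since $c$ is even, the second Stiefel-Whitney class of $\CP^2$ vanishes on all these classes. Thus $W$ is spin.

We next describe a handle decomposition of $W$. The function $|z_2|^2$ on $Z = \CP(a^2,b^2,c^2)$ is critical only at $p_2$ and along the two-sphere $\{z_2 = 0\}$, which contains $p_0$ and $p_1$. Therefore the complement of a ball around $p_2$ is an orbifold disk bundle over this sphere. We divide the sphere into two disks, centered at $p_0$ and $p_1$, and an annulus. Over the disks lie conical neighborhoods of $p_0$ and $p_1$, and over the annulus lies a copy of $S^1 \times [0,1] \times D^2$. It follows that $W$ is obtained from $B_a \sqcup B_b$ by attaching $S^1 \times [0,1] \times D^2$ along a solid torus in $\partial B_a$ and a solid torus in $\partial B_b$. This round handle consists of a one-handle joining $B_a$ to $B_b$, and a two-handle attached along the band sum of the two core circles over that one-handle.

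After cancelling the joining one-handle against a zero-handle, we see that the five-manifold $W \times [0,1]$ has one zero-handle, two one-handles $x,y$, and three two-handles. The latter are attached along words of the form
\[x^a, \qquad y^b, \qquad x^i y^j.\]
A handle slide replaces one word by the product of a conjugate of this word with a conjugate of another word or of its inverse. Now, the words
\[(x^k y^l)(y^{l'} x^{k'}) \quad \text{and} \quad (x^k y^l)(x^{k'} y^{l'})^{-1}\]
are conjugate to $x^{k+k'} y^{l+l'}$ and $x^{k-k'} y^{l-l'}$, respectively. Hence all elementary row operations on the vectors $(a,0)$, $(0,b)$, $(i,j)$ can be realized while keeping each word in the form $x^k y^l$. These vectors generate $\mathbb{Z}^2$, because $H_1(W) = 0$. We can therefore reduce the three words to $x$, $y$, and $1$.

The attaching circles lie in a four-manifold, where homotopic links are isotopic. So the first two two-handles cancel the one-handles. What remains is $D^5$ with a single two-handle, that is, a linear $D^3$-bundle over $S^2$. This bundle is trivial since $W$ is spin. Thus $\partial(W \times [0,1]) \cong S^2 \times S^2$. \\

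We can now construct the metrics. Let $M$ be one of the connected sums in Theorem \ref{unbounded}. Given $A$, choose a Markov triple $1 < a < b < c$ with $c$ even and $\pi a^2 > A$. By (\ref{decomposition}) and Proposition \ref{double}, each of $\CP^2$, $\overline{\CP}{}^2$, and $S^2 \times S^2$ is a union of copies of $X$, $B_a$, $B_b$, and $B_c$, glued along lens spaces. To form the connected sum, including the summands $S^1 \times S^3$, we remove further balls from the copies of $X$ and match the new boundary spheres by linear isometries.

We equip these manifolds with the metrics of Proposition \ref{weighted} and Lemma \ref{balls}, using one small value of $\delta$ for all of them. Diffeomorphic lens spaces of the same constant curvature are isometric, and every diffeomorphism of a lens space is isotopic to an isometry \cite{Bonahon}. So we may assume that all gluing maps are isometries. Every piece satisfies $R \geq 1$ and $\sys_2 > A$. Inserting long cylinders and applying Lemma \ref{necks}, we obtain a metric $g$ on $M$ with $R \geq 1$ and $\sys_2(M,g) \geq A$.

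Finally, each piece lies in a punctured simply connected summand of $M$. Hence the universal cover $\tilde M$ is assembled from isometric copies of the same pieces, and Lemma \ref{necks} gives $\sys_2(\tilde M) \geq A$ if the cylinders are long enough. The group $\pi_2(M) = H_2(\tilde M;\mathbb{Z})$ is a direct sum of copies of the second homology groups of the summands, so it has no torsion. It follows that $\mathscr{A}(M,g) \geq \sys_2(\tilde M) \geq A$.

\section{Proof of Theorem \ref{unbounded} in higher dimensions}

It remains to treat $\CP^n$ for $n \geq 3$. By the Hurewicz theorem, it suffices to estimate $\sys_2$. We will use the decomposition
\begin{equation}
\label{join}
\CP^{k+m} = (S^{2k+1} \times D^{2m})/S^1 \, \cup \, (D^{2k+2} \times S^{2m-1})/S^1,
\end{equation}
where the circle acts by scalar multiplication on each factor.

Two metrics of positive scalar curvature on a closed manifold $N$ are called concordant if they are the boundary values of a metric on $N \times [0,1]$ which has $R > 0$ and is a product near the boundary. This holds in particular if they are joined by a path of metrics with $R > 0$, as one sees by traversing the path slowly.

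\begin{lemma}
\label{shrink}
Let $V$ be a piece with $R > 0$ whose boundary satisfies $R \geq \frac{1}{2}$. Then the metric on $V$ can be deformed to one with $R \geq \frac{1}{4}$, through metrics which have $R > 0$ and are unchanged near $\partial V$. Invariance under a circle action can be preserved.
\end{lemma}

\textbf{Proof.}
Let $h$ be the boundary metric. We multiply the metric on $V$ by $e^{-2T}$, where $T$ is large, and attach a long collar $dt^2 + e^{2\eta(t)} h$. Here $\eta$ increases from $-T$ to $0$ and is constant near both ends. The scalar curvature of the collar is $e^{-2\eta} R_h - O(|\eta''| + |\eta'|^2)$, which is at least $\frac{1}{4}$ if $\eta$ varies slowly. To return to the original metric, we replace $T$ and $\eta$ by $sT$ and $s\eta$, let $s$ decrease from $1$ to $0$, and then shorten the collar. \\

If a circle acts freely and isometrically on a Riemannian manifold, and $\xi$ is a unit vector tangent to an orbit, then O'Neill's formula gives
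\begin{equation}
\label{oneill}
R_{\text{\rm quotient}} \geq R - 2 \Ric(\xi,\xi).
\end{equation}
Let $\theta$ be the standard connection form of the Hopf fibration. Given a metric $g$ on $\CP^k$, we consider the invariant metric $g_\varepsilon = g + \varepsilon^2 \theta^2$ on $S^{2k+1}$. Its scalar curvature is $R_g + O(\varepsilon^2)$, and its Ricci curvature on a unit vertical vector is $O(\varepsilon^2)$. We also fix a rotationally symmetric metric $e$ on $D^{2m}$ which is a product near the boundary and induces the unit round metric on $S^{2m-1}$.

\begin{lemma}
\label{disk.bundle}
Suppose that $R_g \geq 1$ on $\CP^k$. For all sufficiently small $\varepsilon$ and all sufficiently large $\Lambda$, the quotient of $g_\varepsilon + \Lambda^2 e$ makes $Y = (S^{2k+1} \times D^{2m})/S^1$ a piece with $R \geq \frac{1}{2}$ and $\sys_2(Y) \geq \sys_2(\CP^k,g)$.
\end{lemma}

\textbf{Proof.}
The component of $\xi$ along $S^{2k+1}$ is vertical and has length at most $1$, and the curvature of $\Lambda^2 e$ is $O(\Lambda^{-2})$. Hence (\ref{oneill}) gives $R_Y \geq 1 - O(\varepsilon^2) - O(\Lambda^{-2})$. The second claim holds because the projection $Y \to (\CP^k,g)$ is a $1$-Lipschitz homotopy equivalence. \\

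We also need the following form of the surgery theorem.

\begin{proposition}
\label{surgery}
Let $V_0$ and $V_1$ be compact spin manifolds of the same dimension, $6$ or $7$, with the same (possibly empty) spin boundary. If $V_1$ is connected and simply connected, then it is obtained from $V_0$ by surgeries of codimension at least $3$ in the interior. Consequently, a metric with $R > 0$ on $V_0$ gives rise to a metric with $R > 0$ on $V_1$ which agrees with it near the boundary.
\end{proposition}

This is the argument of Gromov and Lawson \cite{Gromov-Lawson}. The spin bordism groups vanish in dimensions $6$ and $7$, so $V_0$ and $V_1$ are spin bordant relative to the boundary. The bordism can be made $2$-connected, and is then built from $V_1$ with handles of index at least $3$. By a theorem of Gajer \cite{Gajer}, a metric with $R > 0$ on a closed manifold also extends over the trace of a surgery of codimension at least $3$. The extension has $R > 0$ and is a product near the boundary, and the new boundary metric agrees with the old one outside a small neighborhood of the surgery sphere.

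In the next proof, we correct a concordance class by taking a connected sum with a sphere. This idea is familiar from the work of Hajduk and Stolz (cf. \cite{Stolz}).

\begin{proposition}
\label{cp3}
For every $A > 0$, there is a metric on $\CP^3$ which satisfies $R \geq 1$ and $\sys_2 \geq A$, and is concordant to the Fubini-Study metric $g_{FS}$.
\end{proposition}

\textbf{Proof.}
By (\ref{join}), we have $\CP^3 = Y \cup D^6$, where $Y = (S^5 \times D^2)/S^1$. By Section \ref{dimension.four} and Lemma \ref{disk.bundle}, we can make $Y$ a piece with $R \geq \frac{1}{2}$ and $\sys_2(Y) > 4A$. As $\CP^3$ is spin, so is $Y$. Proposition \ref{surgery}, applied with $V_0 = Y$ and $V_1 = D^6$, shows that the metric on $Y$ extends to a metric $g_0$ with $R > 0$ on $\CP^3$ for which $D^6$ is a piece.

Next, let $V_0$ be the disjoint union of $(\CP^3,g_{FS})$ and an oppositely oriented copy of $(\CP^3,g_0)$, and let $V_1 = S^6$. By Proposition \ref{surgery} and Gajer's theorem, there is a seven-dimensional spin piece with $R > 0$ whose boundary consists of $V_0$ and a six-sphere. To it we attach the trace of a connected sum of this sphere with $(\CP^3,g_0)$, taken at an interior point of $D^6$. The result is a spin piece with $R > 0$ whose boundary consists of $(\CP^3,g_{FS})$ and $(\CP^3,g_1)$, where $g_1 = g_0$ near $Y$. Applying Proposition \ref{surgery} once more, we replace this piece by $\CP^3 \times [0,1]$. Hence $g_1$ is concordant to $g_{FS}$.

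We now apply Lemma \ref{shrink} to $(D^6,g_1)$, and insert a long cylinder between $Y$ and $D^6$. Neither operation changes the concordance class. By Lemma \ref{necks}, the resulting metric satisfies $R \geq \frac{1}{4}$ and $\sys_2 \geq 4A$. It remains to multiply it by $\frac{1}{4}$. \\

Finally, suppose that $n = m+3$ with $m \geq 1$. Choose a metric $g$ on $\CP^3$ as in Proposition \ref{cp3} with $\sys_2 > 8A$, and let $G$ be a concordance from $g_{FS}$ to $g$. Fix $\varepsilon \in (0,1)$ so small that Lemma \ref{disk.bundle} applies, that $g_\varepsilon$ satisfies $R \geq \frac{1}{2}$, and that the metric $G + \varepsilon^2 \theta^2$ on $S^7 \times [0,1]$ satisfies $R > 0$.

The Berger metrics $g_{FS} + t^2 \theta^2$, $\varepsilon \leq t \leq 1$, have positive scalar curvature, and the last of them is round. We can therefore close up the end $S^7 \times \{0\}$ by slowly traversing this path and adding a rotationally symmetric cap. In view of Lemma \ref{shrink}, we obtain an $S^1$-invariant metric $\hat g$ with $R \geq \frac{1}{4}$ which makes $D^8$ a piece with boundary $(S^7,g_\varepsilon)$.

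Let $V$ be the Riemannian quotient of $(D^8,\hat g) \times S^{2m-1}(\Lambda)$ by the circle action, where the sphere has radius $\Lambda$. The orbits in the second factor have length $2\pi\Lambda$, so the component of $\xi$ along $D^8$ has length $O(\Lambda^{-1})$. By (\ref{oneill}), we have $R_V \geq \frac{1}{4} - O(\Lambda^{-2})$. Moreover, the projection $V \to (\CP^{m-1},\Lambda^2 g_{FS})$ is a $1$-Lipschitz homotopy equivalence, so $\sys_2(V) \geq \pi\Lambda^2$.

For large $\Lambda$, both $V$ and the piece $Y = (S^7 \times D^{2m})/S^1$ from Lemma \ref{disk.bundle} therefore satisfy $R \geq \frac{1}{8}$ and $\sys_2 > 8A$. They induce the same metric on their common boundary, and their union is $\CP^n$ by (\ref{join}). Lemma \ref{necks} gives a metric on $\CP^n$ with $R \geq \frac{1}{8}$ and $\sys_2 \geq 8A$. Multiplying it by $\frac{1}{8}$, we obtain Theorem \ref{unbounded}.

\end{document}
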